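\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Weak normalizations of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of moduli of the normalization of an irreducible complex plane curve is at most the first Betti number of the plane curve, whatever its degree and singularities. It follows that a very general curve of genus $g\ge 4$ is not the weak normalization of any plane curve; that is, it has no injective morphism to $\PP^2$. The bound on the genus is sharp. The same argument proves that rational cuspidal curves with at least three cusps are projectively rigid, as conjectured by Flenner and Zaidenberg. We end with an application to the number of elements needed to generate an ideal up to weak subintegral closure.
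\end{abstract}
\maketitle

\section{Introduction}

In this paper we ask which smooth projective curves are weak normalizations of plane curves. We work over $\C$, where weak normalization and seminormalization agree.

We begin with some background. Weak normalization was introduced by Andreotti and Norguet \cite{AN} in 1967, and Andreotti and Bombieri \cite{AB} used it to study morphisms of varieties that are homeomorphisms. Vitulli and Leahy \cite{VL} defined the corresponding operation on ideals, the weak subintegral closure ${}^*I$. Gaffney and Vitulli \cite{GV} then developed this operation alongside integral closure. For an ideal $I$ of finite colength they showed that $h\in{}^*I$ exactly when the blow-up of $I+(h)$ maps homeomorphically to the blow-up of $I$, and they computed the weak subintegral closure of a minimal reduction.

In the theory of integral closure, Noether normalization and the existence of minimal reductions tell us how many elements we need: the answer is a dimension. The parallel question for weak subintegrality asks how small a projective space receives an injective morphism from a given variety. It is already difficult for curves. Every smooth projective curve embeds in $\PP^3$ and projects to a plane curve with nodes. Does every curve have an \emph{injective} morphism to $\PP^2$? Equivalently, does every curve have a \emph{cuspidal} plane model, one with a single branch at each point? (For related questions about injective map germs, see \cite{Pe,Po}.)

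In 1981 Piene \cite{Pi}, motivated by Ferrand's work on set-theoretic complete intersections, studied the cuspidal projections of a given space curve. She showed that a general canonical curve of genus $4$ has none. Tono \cite{To} later bounded the number of cusps of a cuspidal curve in terms of its genus. When all degrees are allowed, the question has to our knowledge remained open in every genus $g\ge4$; see \cite{BV,Go}. One cannot simply count conditions, because equisingular families may have more than the expected dimension.

The same difficulty appears in genus zero. Flenner and Zaidenberg \cite{FZ1,FZ2} conjectured that rational cuspidal curves with at least three cusps are projectively rigid and unobstructed. Palka and Pe\l ka have approached this through a classification that assumes Palka's negativity conjecture; see \cite{PP}.

Our main result, Theorem \ref{main}, says that the normalization of an irreducible plane curve $\Gamma$ can be defined over a field of transcendence degree at most $b_1(\Gamma)$. For a cuspidal curve of genus $g$ this number is $2g$. We deduce that every curve of genus $g$ has an injective morphism to $\PP^2$ if and only if $g\le 3$ (Corollary \ref{injective}). When $b_1(\Gamma)=0$ the argument gives the projective rigidity conjectured by Flenner and Zaidenberg (Theorem \ref{rigid}). We do not prove unobstructedness, and we do not exhibit a curve over $\Qb$ without a cuspidal model.

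In section 2 we fix notation and state the results that we quote. In section 3 we bound the number of moduli by $b_1(\Gamma)$ plus a correction term, which is the difference of the dimensions of two spaces of sections. This use of Riemann--Roch follows \cite{FZ1,To}, and the model we construct is the almost minimal model of the theory of open surfaces \cite{Mi}.

Section 4 contains the main step. The cyclic cover of the plane branched along $\Gamma$ carries a natural volume form, whose divergence operator maps the first of our two spaces to the second. We use a Massey product of holomorphic $1$-forms to embed the kernel of this operator in its cokernel. This works unless the cover is fibered over a hyperbolic curve, a case that we treat in section 5. Cyclic covers have been applied to plane curves since Zariski; see \cite{Es}. The idea that a multivalued volume form controls moduli is familiar from Deligne and Mostow \cite{DM}. The closest earlier result we know is Walther's bound for certain graded pieces of the Jacobian module by the cohomology of the Milnor fiber \cite{Wal}, which Dimca and Sticlaru \cite{DS} applied to rational cuspidal curves.

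In section 6 we prove the two theorems, give examples, and return to the weak subintegral closure of ideals.

\section{Preliminaries}

In this section we relate the weak normalization of a curve to its topology, and we make precise what we mean by a number of moduli. We write $e(\;)$ for the topological Euler characteristic and $\chi(\;)$ for that of a coherent sheaf. A \emph{smooth pair} is a smooth projective surface together with a reduced divisor with simple normal crossings.

\begin{notation}
Throughout, $\Gamma=V(f)\subset\PP^2$ is a reduced irreducible curve of degree $d$, and $\nu\colon C\to\Gamma$ is its normalization. We let $g$ be the genus of $C$ and put
$$b=b_1(\Gamma),\qquad U=\PP^2\setminus\Gamma .$$
By blowing up over the singular points of $\Gamma$ we obtain a smooth pair $(X,D)$ with $X\setminus D=U$. The divisor $D$ is connected and its components span $H^2(X,\C)$. We write $K=K_X$. The affine surface $U$ is of \emph{log general type} if $K+D$ is big.
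\end{notation}

The sections of the weak normalization ${}^*\cO_\Gamma$ are the functions on $C$ that are constant on the fibers of $\nu$. As a topological space, $\Gamma$ is obtained from $C$ by identifying the points of each fiber. Hence
\begin{equation}\label{betti}
b-2g=\sum_{p\in\Gamma}\bigl(\#\nu^{-1}(p)-1\bigr)=\operatorname{length}\bigl(\nu_*\cO_C/{}^*\cO_\Gamma\bigr),\qquad e(U)=b+1 .
\end{equation}
Thus $b=2g$ if and only if $\Gamma$ is cuspidal, and this holds if and only if $C$ is the weak normalization of $\Gamma$. An injective morphism from a smooth projective curve to $\PP^2$ is birational onto its image, so it is the normalization of a cuspidal curve.

\begin{definition}
A complex variety, possibly with divisors or a finite group action, \emph{has at most $m$ moduli} if it is isomorphic to one defined over an algebraically closed subfield of $\C$ of transcendence degree at most $m$ over $\Q$. A curve of genus $g\ge2$ is \emph{very general} if its point in $\mathcal M_g$ lies on no proper closed subvariety defined over $\Qb$.
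\end{definition}

A very general curve cannot have at most $3g-4$ moduli. On the other hand, by Riemann's existence theorem, a Galois cover of $\PP^1$ unramified outside $m+3$ points has at most $m$ moduli. This includes the group action and the preimages of those points.

\begin{lemma}\label{kuranishi}
A smooth pair $(X',D')$ has at most $h^1(T_{X'}(-\log D'))$ moduli.
\end{lemma}

\begin{proof}
Let $m$ be the least transcendence degree of a field of definition. Our pair is then the fiber, at a point generic over $\Qb$, of a family of smooth pairs over a smooth affine $\Qb$-variety $M$ of dimension $m$. Near that point the family is induced from the Kuranishi family, whose base has dimension at most $h^1(T_{X'}(-\log D'))$ \cite{Ka}.

Suppose that $m$ is larger than this. Then uncountably many points of $M$ have fiber isomorphic to $(X',D')$. These points form a countable union of constructible sets, which must therefore contain an algebraic curve. Some coordinate function of $M$ is nonconstant on that curve, and so takes a rational value at one of its points. The fiber at that point is defined over a field of transcendence degree less than $m$, a contradiction.
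\end{proof}

The \emph{multiplicity} of a member of a pencil is the greatest common divisor of the multiplicities of its components. The next fact is classical.

\begin{lemma}\label{pencil}
A pencil of plane curves with irreducible general member has at most two members of multiplicity greater than one. If there are two, their multiplicities are coprime.
\end{lemma}

\begin{proof}
The complement of the base points is simply connected. Since the general fiber is connected, the fundamental group of this complement maps onto the orbifold fundamental group of $\PP^1$ with cone points given by the multiplicities. The latter group is trivial only in the stated cases.
\end{proof}

We now state four results from the literature. The first is due to Wakabayashi \cite{Wak}, and the second to Miyanishi and Tsunoda \cite{MT}.

\begin{theorem}\label{wak}
If $g\ge2$, or if $\Gamma$ is rational with at least three cusps, then $U$ is of log general type.
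\end{theorem}

\begin{theorem}\label{noline}
A smooth $\Q$-acyclic affine surface of log general type contains no closed curve isomorphic to $\mathbb A^1$.
\end{theorem}

Let $\varphi\colon Z\to B$ be a surjective morphism from a smooth affine surface to a smooth curve, with irreducible general fiber $F$. We call $s\in B$ \emph{typical} if, near $s$, the surface $Z$ is the complement in a smooth projective family of curves of a divisor \'etale over $B$. This is equivalent to local $C^\infty$ triviality of $\varphi$. Indeed, in the locally trivial case the boundary curves in the completed fiber can be contracted to leave a smooth fiber. What remains of the boundary is a divisor, since $Z$ is affine, and it has the same number of points in each fiber.

The third result is due to Suzuki \cite{Su} and Zaidenberg \cite{Za}; see also \cite{Gu}.

\begin{theorem}\label{suzuki}
With this notation, suppose that $e(F)<0$. Then in the formula
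$$e(Z)=e(B)e(F)+\sum_{s\in B}\bigl(e(\varphi^{-1}(s))-e(F)\bigr)$$
every term of the sum is nonnegative, and a term is zero only if $s$ is typical.
\end{theorem}

The fourth is the theorem of Parshin and Arakelov, in the form for punctured curves given by Imayoshi and Shiga \cite{IS}. A family is \emph{isotrivial} if its typical fibers are all isomorphic.

\begin{theorem}\label{arakelov}
Fix a smooth curve $B$ and the topological type of $F$, with $e(F)<0$. Up to isomorphism there are only finitely many non-isotrivial families of this type for which every point of $B$ is typical.
\end{theorem}

If $B$ is defined over an algebraically closed field $k\subset\C$, then so is each of these families. To see this, spread the family out over a $k$-variety. By finiteness, its isomorphism class is constant on a dense open set, which contains $k$-points and points generic over $k$. The generic points are all conjugate over $k$, so they all have the isomorphism class found at those $k$-points.

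\section{Counting Logarithmic Deformations}

Throughout this section $U$ is of log general type. We put
$$\cV=\Omega^1_X(\log D)\otimes\cO_X(K).$$
By Serre duality, $H^0(\cV)$ is dual to the obstruction space $H^2(T_X(-\log D))$. We first pass to a model on which a vanishing theorem holds.

\begin{lemma}\label{model}
There is a birational morphism $\sigma\colon X\to X'$ such that $X'$ and $D'=\sigma_*D$ form a smooth pair with the following properties.
\begin{enumerate}
\item The surface $U'=X'\setminus D'$ is isomorphic to an open subset of $U$, and $e(U')\le e(U)$.
\item $H^1(X',2K_{X'}+D')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimal model program for $(X,D)$ gives a birational morphism $\rho\colon X\to Y$ such that $(Y,D_Y)$ is divisorially log terminal, where $D_Y=\rho_*D$, and $K_Y+D_Y$ is nef and big \cite{KM}. We have
$$K+D=\rho^*(K_Y+D_Y)+N,$$
where $N$ is effective and its support is the whole exceptional locus. Since $D$ is not negative definite, $D_Y\ne0$. Every exceptional fiber meets $D$, because $U$ is affine. Since $D$ is connected, every exceptional fiber lies over $D_Y$.

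At a node of $D_Y$ the surface $Y$ is smooth and $\rho$ is an isomorphism. Otherwise $\rho$ would factor through the blow-up of the node, whose exceptional curve would have coefficient at most $0$ in $N$. At all other points $D_Y$ is smooth. The minimal resolution of a singular point of $Y$ is a chain of rational curves, which meets the strict transform of $D_Y$ transversally at one end \cite[Theorem 4.15]{KM}.

Let $X'$ be the minimal resolution of $Y$, with exceptional curves $E_j$, and let $\sigma\colon X\to X'$ be the induced morphism. The pullback of $K_Y+D_Y$ to $X'$ is
$$P=K_{X'}+\wt D_Y+\sum a_jE_j,\qquad 0<a_j<1,$$
where $\wt D_Y$ is the strict transform. Since $K_{X'}+D'-P=\sigma_*N$ is effective, every $E_j$ occurs in $D'$. So $D'$ is the full preimage of $D_Y$ and has simple normal crossings. Moreover $\lceil P\rceil=K_{X'}+D'$, and (2) follows from the Kawamata--Viehweg vanishing theorem.

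Finally, $U'\cong X\setminus\rho^{-1}(D_Y)$. The curve $\rho^{-1}(D_Y)$ consists of the strict transform of $D_Y$ and of trees of rational curves, each attached at one point. As $D$ is connected and contains that strict transform, $\rho^{-1}(D_Y)\setminus D$ can be partitioned into affine lines. This gives (1).
\end{proof}

\begin{proposition}\label{count}
The open subset $U'$ of $U$ has at most
$$b+h^0(X,\cV)-h^0(X,2K+D)$$
moduli.
\end{proposition}

\begin{proof}
Put $T'=T_{X'}(-\log D')$ and $\cV'=\Omega^1_{X'}(\log D')\otimes\cO(K_{X'})$. Riemann--Roch gives
$$\chi(\cO_{X'})-\chi(T')+\chi(\textstyle\bigwedge^2T')=c_2(T')=e(U').$$
Here $\chi(\cO_{X'})=1$. We have $h^0(T')=0$, since $U'$ is of log general type and so has a finite automorphism group. Serre duality and Lemma \ref{model} give $h^2(T')=h^0(\cV')$ and
$$\chi(\textstyle\bigwedge^2T')=\chi(2K_{X'}+D')\ge h^0(2K_{X'}+D').$$
Therefore
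$$h^1(T')\le e(U')-1+h^0(\cV')-h^0(2K_{X'}+D').$$

Now $e(U')-1\le b$ by (\ref{betti}). Sections of $2K+D$ push forward to sections of $2K_{X'}+D'$, so $h^0(2K+D)\le h^0(2K_{X'}+D')$. Sections of $\cV'$ pull back to sections of $\cV$: along a $\sigma$-exceptional curve the logarithmic $1$-form has at most a simple pole, while the $2$-form vanishes. So $h^0(\cV')\le h^0(\cV)$, and we conclude by Lemma \ref{kuranishi}.
\end{proof}

\section{The Cyclic Cover and a Divergence Operator}

We now compare the two spaces of sections in Proposition \ref{count}. First we need some notation.

\begin{notation}
Let $S\subset\PP^3$ be the normal surface $w^d=f(x,y,z)$, on which $\mu_d$ acts through $w$. Its open subset $\wt U=\{w\ne0\}$ is an \'etale Galois cover of $U$. Choose an equivariant resolution $V\to S$, isomorphic over $\wt U$, such that there is a morphism $q\colon V\to X$ and $\wt D=V\setminus\wt U$ has simple normal crossings. One component of $\wt D$ dominates $\Gamma$. The others are contracted in $S$, so their intersection matrix is negative definite. Put
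$$\omega=\frac{x\,dy\wedge dz-y\,dx\wedge dz+z\,dx\wedge dy}{w^3}.$$
This is a rational $2$-form on $V$ with no zeros or poles on $\wt U$, and it is an eigenvector for $\mu_d$.
\end{notation}

For $\theta\in H^0(X,\cV)$, define a rational $1$-form $\eta_\theta$ on $V$ by
$$q^*\theta=\eta_\theta\otimes\omega .$$
All the forms $\eta_\theta$ are regular on $\wt U$ and transform by the same character of $\mu_d$. We define the \emph{divergence}
$$\nabla\colon H^0(X,\cV)\longrightarrow H^0(X,2K+D)$$
by $q^*\nabla\theta=d\eta_\theta\otimes\omega$. To check that this makes sense, choose a local generator $\kappa$ of $\cO_X(K)$ and write $\theta=\beta\otimes\kappa$ and $\omega=u\,q^*\kappa$. Then $u^d$ is a function on $X$ with zeros and poles only along $D$, so $du/u$ is a logarithmic form on $X$. Hence
$$\nabla\theta=\Bigl(d\beta-\frac{du}{u}\wedge\beta\Bigr)\otimes\kappa$$
is a section of $\Omega^2_X(\log D)\otimes\cO_X(K)=\cO_X(2K+D)$. We let $W=\ker\nabla$.

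\begin{lemma}\label{holo}
If $\theta\in W$, then $\eta_\theta$ is holomorphic on $V$.
\end{lemma}

\begin{proof}
Over a general point of $\Gamma$, the form $\eta_\theta$ is $w^3$ times a logarithmic form, so it is holomorphic there. Thus $\eta_\theta$ is a closed meromorphic form whose poles lie on a negative definite curve. The residue divisor of a closed form is homologous to zero, so all residues vanish.

Hence $\eta_\theta$ has local meromorphic primitives, which differ by constants. Let $Z$ be their common polar divisor. Their principal parts define a nonzero section of $\cO_V(Z)$ on each component of $Z$. So $Z^2\ge0$, and therefore $Z=0$.
\end{proof}

In particular, $\nabla$ is injective if $V$ has no holomorphic $1$-forms. In general we use the elements of the kernel to construct elements of the cokernel.

\begin{lemma}\label{massey}
Fix $\theta\in W$ and put $\eta=\eta_\theta$. There is an antilinear map
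$$M\colon W\longrightarrow H^0(X,2K+D)$$
with the following property. If $M(\theta')$ is in the image of $\nabla$, and $\eta'=\eta_{\theta'}$, then the class of $\eta\wedge\overline{\eta'}$ in $H^2(V,\C)$ is a linear combination of components of $\wt D$ on which $\eta$ pulls back to zero.
\end{lemma}

\begin{proof}
Let $\theta'\in W$. By Lemma \ref{holo}, $\eta\wedge\overline{\eta'}$ is a smooth closed $(1,1)$-form on $V$, and it is $\mu_d$-invariant. The direct image of its class lies in $H^2(X,\C)$ and so restricts to zero on $U$. By invariance, the class itself restricts to zero on $\wt U$. Hence
$$[\eta\wedge\overline{\eta'}]=\sum c_j[\wt D_j],$$
where the $\wt D_j$ are the components of $\wt D$ and $c_j\in\C$.

Let $s_j$ be the canonical section of $\cO_V(\wt D_j)$, and choose Hermitian metrics on these line bundles. The $\partial\bar\partial$-lemma gives a smooth function $h_0$ on $V$ such that
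$$h=h_0+\frac1{2\pi i}\sum c_j\log\|s_j\|^2$$
satisfies $\partial\bar\partial h=\eta\wedge\overline{\eta'}$ on $\wt U$. After averaging we may assume that $h$ is $\mu_d$-invariant. We make these choices on a basis of $W$ and extend, so that $h$ and the $c_j$ are antilinear in $\theta'$.

Now $\partial h$ is a $C^\infty$ section of $\Omega^1_V(\log\wt D)$. Put $\psi=\eta\wedge\partial h$. On $\wt U$ we have
$$\bar\partial\psi=\eta\wedge\eta\wedge\overline{\eta'}=0,$$
so $\psi$ is a holomorphic section of $\Omega^2_V(\log\wt D)$. Up to a nonzero constant, its residue along $\wt D_j$ is $c_j\,\eta|_{\wt D_j}$.

The tensor $\psi\otimes\omega$ is invariant, so it is the pullback of a holomorphic section $M(\theta')$ of $2K$ over $U$. In the local notation used above,
$$\psi\otimes\omega=(q^*\beta\wedge\partial h)\otimes q^*\kappa .$$
Over a general point of any component of $D$ we have $q^*\Omega^2_X(\log D)=\Omega^2_V(\log\wt D)$. So near such a point $M(\theta')$ is a bounded multiple of a generator of $\cO_X(2K+D)$. It therefore extends to a section of $2K+D$ on $X$.

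Suppose that $M(\theta')=\nabla\theta''$. Then $\psi=d\eta_{\theta''}$ is exact on $\wt U$. Global logarithmic forms inject into the cohomology of $\wt U$ \cite[Corollaire 3.2.13]{De}, so $\psi=0$. Taking residues, we get $c_j\,\eta|_{\wt D_j}=0$ for every $j$.
\end{proof}

\begin{definition}
We say that $\Gamma$ is \emph{fibered} if there are a smooth curve $\wt B$ with $e(\wt B)<0$, an action of $\mu_d$ on $\wt B$, and an equivariant surjective morphism $\wt U\to\wt B$ with irreducible general fiber.
\end{definition}

We can now prove the main inequality.

\begin{proposition}\label{key}
If $\Gamma$ is not fibered, then $h^0(X,\cV)\le h^0(X,2K+D)$.
\end{proposition}

\begin{proof}
Suppose that the inequality fails. Then $\dim W>\dim\operatorname{coker}\nabla$. Fix a nonzero $\theta\in W$ and apply Lemma \ref{massey}. There is a nonzero $\theta'\in W$ such that $M(\theta')$ is in the image of $\nabla$. Thus $[\eta\wedge\overline{\eta'}]=\sum c_j[\wt D_j]$, where $\eta$ pulls back to zero on each curve in the sum. It follows that
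$$\int_V\eta\wedge\overline{\eta'}\wedge\eta'\wedge\overline\eta=\sum c_j\int_{\wt D_j}\eta'\wedge\overline\eta=0,$$
and hence $\eta\wedge\eta'=0$. There are two cases.

Case 1: The forms $\eta$ and $\eta'$ are linearly independent. By the Castelnuovo--de Franchis theorem \cite[Chapter IV]{BHPV}, they are pulled back by a morphism with connected fibers from $V$ onto a smooth curve $\overline B$ of genus at least $2$.

Case 2: The forms are proportional. Taking real parts, we write the class of $i\eta\wedge\overline\eta$ as a real combination $Z$ of components of $\wt D$ on which $\eta$ pulls back to zero. Each of these components has intersection number zero with $Z$. Write $Z=Z_+-Z_-$ with $Z_+$ and $Z_-$ effective and without common components. Since $Z$ has positive intersection with an ample class, $Z_+\ne0$. Also
$$Z_+^2=Z_+\cdot Z_-\ge0 .$$

Let $A$ be the quotient of the Albanese variety of $V$ by the images of the Jacobians of the components of $Z_+$. The form $\eta$ descends to $A$, so the map $V\to A$ is not constant. It contracts the support of $Z_+$, which is not negative definite, so its image is a curve. Its Stein factorization is a morphism onto a smooth curve $\overline B$ of genus at least $1$, and $\eta$ is pulled back from $\overline B$. By Zariski's lemma the support of $Z_+$ is a union of whole fibers. Thus the image of $\wt U$ misses a point of $\overline B$.

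In both cases the image $\wt B$ of $\wt U$ has $e(\wt B)<0$. The general fibers are the integral curves of the eigenform $\eta$, so $\mu_d$ permutes them and the morphism is equivariant. Hence $\Gamma$ is fibered.
\end{proof}

\section{The Fibered Case}

Throughout this section $U$ is of log general type and $\Gamma$ is fibered. Let $\overline B$ be the smooth completion of $\wt B$. Since $U$ is rational, $\overline B/\mu_d=\PP^1$, and we get a morphism $\varphi\colon U\to\PP^1$. Its general fiber $F$ is irreducible. We have $e(F)<0$, because a surface of log general type cannot be fibered by copies of $\C$ or $\C^*$.

\begin{lemma}\label{sigma}
There is a set $\Sigma\subset\PP^1$ of at most $b+3$ points such that every point outside $\Sigma$ is a typical value of $\varphi$.
\end{lemma}

\begin{proof}
Let $\Sigma_0$ consist of the branch points of $\overline B\to\PP^1$ and the points not in $\varphi(U)$. Regard $\varphi$ as a pencil of plane curves. At most one member contains $\Gamma$. Any other member over $\Sigma_0$ lies over a branch point. Its multiplicity is divisible by the ramification index there, because $\wt U\to U$ is \'etale. So $\#\Sigma_0\le3$ by Lemma \ref{pencil}.

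Let $\Sigma_1$ be the set of atypical values outside $\Sigma_0$. By Theorem \ref{suzuki}, $e(\varphi^{-1}(s))-e(F)\ge1$ for $s\in\Sigma_1$. Now apply the same theorem to $\wt U\to\wt B$, whose general fiber $\wt F$ is \'etale over $F$. The points over $s\in\Sigma_1$ together contribute $d\,(e(\varphi^{-1}(s))-e(F))$ to the sum. Hence
$$d(b+1)=e(\wt U)\ge e(\wt B)e(\wt F)+d\cdot\#\Sigma_1>d\cdot\#\Sigma_1 .$$
So $\#\Sigma_1\le b$, and we take $\Sigma=\Sigma_0\cup\Sigma_1$.
\end{proof}

Put $U_1=\varphi^{-1}(\PP^1\setminus\Sigma)$. If $\varphi$ is not isotrivial, Theorem \ref{arakelov} and the remark after it show that $U_1$ has at most $b$ moduli.

If $\varphi$ is isotrivial, then $U_1$ is a fiber bundle with finite monodromy group $G\subset\operatorname{Aut}(F)$. That is,
$$U_1=(F\times T_1)/G,$$
where $T_1\to\PP^1\setminus\Sigma$ is a connected \'etale Galois cover with group $G$. The curve $T_1$ with its action has at most $b$ moduli. It remains to treat $F$.

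\begin{lemma}\label{isotrivial}
If $\varphi$ is isotrivial, then $F$ with its action of $G$ has at most $b$ moduli.
\end{lemma}

\begin{proof}
Let $\overline F$ and $\overline T$ be the smooth completions of $F$ and $T_1$. The curve $\overline F/G$ is dominated by a rational surface, so it is $\PP^1$. Let $n\ge1$ be the number of punctures of $F/G$. Let $m_1,\dots,m_r\ge2$ be the ramification indices over the branch points of $F\to F/G$. It suffices to show that $n+r-3\le b$, that is,
\begin{equation}\label{goal}
e(U)\ge n+r-2 .
\end{equation}
Put $Y=(\overline F\times\overline T)/G$. We call the irreducible fibers of $Y\to\overline T/G$ the \emph{main curves}, and we let $H\subset Y$ be the image of $(\overline F\setminus F)\times\overline T$. We prove (\ref{goal}) in three steps.

Step 1. Let $T\subset\overline T$ be the open set of points whose main curve corresponds to a divisor of $U$. The birational map $(F\times T)/G\dashrightarrow U$ is regular in codimension one. Its source is normal and $U$ is affine, so it is a morphism. It contracts no curve, so it is an isomorphism onto an open set $U_0\subset U$.

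In particular $(F\times T)/G$ is smooth. Nontrivial elements of $G$ have only finitely many fixed points on $F\times T$, so by purity of the branch locus the action is free. It follows that the stabilizer of a point of $F$ acts freely on $T$, and so each $m_j$ divides $e(T)$. The curve $T$ is affine, since $U$ contains no complete curve. Also $e(T)<0$, since $U_0$ is of log general type. By the Hurwitz formula,
\begin{equation}\label{eU0}
e(U_0)=|e(T)|\,\lambda,\qquad\text{where}\quad\lambda=n-2+\sum_{j=1}^r\Bigl(1-\frac1{m_j}\Bigr)>0 .
\end{equation}

Step 2. Since $U_0$ is affine, $U\setminus U_0$ is empty or a curve. Each of its irreducible components is contracted to a point of $Y$. Let $R$ be one of its connected components. We claim that $e(R)\ge0$, and that $e(R)>0$ unless $R$ is contracted to a point of $H$.

Choose a smooth completion $\wh X$ of $U_0$ that dominates $X$ and $Y$, in which the boundary and the fibers over $\overline T/G$ have simple normal crossings. As $Y$ has quotient singularities, each of these fibers is a tree, made up of a main curve and of rational trees $\wh X_y$ over points $y\in Y$. Let $\wh D$ and $\wh R$ be the preimages of $D$ and $R$. They are connected and disjoint. A main curve can lie in $\wh R$ only if it is contracted to a point of $U$, and then it is rational. So the closure of $\wh R$ is a tree of rational curves, and
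$$e(R)=1+c-\epsilon .$$
Here $c\ge1$ is the number of irreducible components of $R$, and $\epsilon$ is the number of \emph{ends}, that is, of points where the closure of $\wh R$ meets $\wh D$.

Each end lies on the closure of a component of $R$, and hence in some tree $\wh X_y$. The connected curve $\wh D$ can leave $\wh X_y$ by at most two exits: the main curve and, if $y\in H$, the strict transform of $H$. So every end in $\wh X_y$ is joined within $\wh D\cap\wh X_y$ to an exit. Two ends cannot be joined to the same exit, since the fiber has no loop.

If $\wh R$ contains no main curve, it lies in a single $\wh X_y$. Then $\epsilon\le2$, and $\epsilon\le1$ if $y\notin H$. If $\wh R$ contains a main curve, that curve is not an exit. There is then at most one end over each $y$, so $\epsilon\le c$. This proves the claim. In particular $e(U)\ge e(U_0)$.

Step 3. If $r=0$, then (\ref{goal}) follows from (\ref{eU0}). If $r>0$, then $|e(T)|\ge m_1\ge2$, and
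$$e(U_0)\ge2\lambda\ge2n+r-4\ge n+r-3 .$$
So (\ref{goal}) holds unless all of these are equalities. In that case $n=1$, every $m_j$ is $2$, and $r\ge3$ because $\lambda>0$.

Consider then the pencil $\PP^2\dashrightarrow\overline F/G$. Its general member is birational to $\overline T$, and so is irreducible. In the $r$ members over the branch points, every component that meets $U_0$ has multiplicity $2$. At most one of these members contains $\Gamma$, and by Lemma \ref{pencil} at most one has even multiplicity. Hence one of them contains an irreducible component of $U\setminus U_0$. This component maps to a point of $F/G$, so it is not contracted to a point of $H$. Step 2 now gives $e(U)>e(U_0)$, which proves (\ref{goal}).
\end{proof}

\section{The Main Theorems and Connections with Reductions}

We first collect what we have proved.

\begin{proposition}\label{summary}
If $U$ is of log general type, then it has a dense open subset $U_1$ for which one of the following holds.
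\begin{enumerate}
\item The surface $U_1$ has at most $b$ moduli.
\item $U_1=(F\times T_1)/G$, where $G$ is a finite group acting on the smooth curves $F$ and $T_1$, and each curve with its action has at most $b$ moduli.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\Gamma$ is not fibered, (1) follows from Propositions \ref{count} and \ref{key}. If $\Gamma$ is fibered, section 5 gives (1) in the non-isotrivial case and (2) in the isotrivial case.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma\subset\PP^2$ be any reduced irreducible curve. Then its normalization $C$ can be defined over a field of transcendence degree at most $b_1(\Gamma)$ over $\Q$.
\end{theorem}

\begin{proof}
This is clear for $g\le1$. For $g\ge2$, Theorem \ref{wak} allows us to apply Proposition \ref{summary}. A birational map of smooth projective surfaces contracts only rational curves. So $C$ is birational to a boundary component of every smooth completion of $U_1$.

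In case (1) we choose the completion over the field of definition of $U_1$. In case (2) we choose a resolution of $(\overline F\times\overline T)/G$, where the bars denote smooth completions. Its exceptional curves are rational, so $C$ is a quotient of $\overline F$ or of $\overline T$ by a subgroup of $G$. In both cases $C$ has at most $b$ moduli.
\end{proof}

An $m$-dimensional constructible subset of $\mathcal M_g$ contains points of transcendence degree at least $m$. So the theorem also says that an algebraic family of irreducible plane curves of geometric genus $g$ and first Betti number $b$ has image of dimension at most $b$ in $\mathcal M_g$. We can now answer the question in the introduction.

\begin{corollary}\label{injective}
Let $C$ be a very general curve of genus $g\ge4$. Then every plane curve $\Gamma$ birational to $C$ satisfies
$$\operatorname{length}\bigl(\nu_*\cO_C/{}^*\cO_\Gamma\bigr)\ge g-3 .$$
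Consequently, the following conditions on an integer $g\ge0$ are equivalent.
\begin{enumerate}
\item Every smooth projective curve of genus $g$ has an injective morphism to $\PP^2$.
\item Every such curve is the weak normalization of a plane curve.
\item $g\le3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main} gives $b\ge3g-3$, and the inequality follows from (\ref{betti}). We saw in section 2 that (1) and (2) are equivalent, and the inequality shows that they imply (3).

A curve of genus at most $3$ is either a smooth plane curve or hyperelliptic. A hyperelliptic curve has a model $y^2=p(x)$, with $p$ squarefree of odd degree. This model is smooth in the affine plane and has one branch at infinity, so it is cuspidal.
\end{proof}

\begin{example}
For cuspidal curves the bound $2g$ is attained when $3\le g\le6$. Smooth quartics have $6$ moduli. Quintics with $c\le2$ ordinary cusps have genus $g=6-c$ and depend on $12-2c=2g$ parameters up to projective equivalence. A given curve has only finitely many such models. In genus $5$ and $6$ the net of degree $5$ is unique. In genus $4$ it is $|K_C-p|$, where $p$ lies in a ramified fiber of a trigonal pencil.

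In every genus $g\ge2$ the hyperelliptic curves give $2g-1$ moduli. So the bound is never more than one away from the best possible.
\end{example}

Next we consider the case $b=0$, where the argument applies to the plane curve itself.

\begin{theorem}\label{rigid}
Let $\Gamma$ be a rational cuspidal curve with at least two cusps whose complement is of log general type. Then $\Gamma$ is projectively equivalent to a curve defined over $\Qb$.

In particular, rational cuspidal curves with at least three cusps are projectively rigid: in each degree they form finitely many orbits of $\mathrm{PGL}_3(\C)$.
\end{theorem}

\begin{proof}
Since $b=0$, in both cases of Proposition \ref{summary} the surface $U_1$ is defined over $\Qb$. Complete it to a smooth pair $(X_1,D_1)$ over $\Qb$. Let $\wh X\to X_1$ be the minimal resolution of the indeterminacy of $X_1\dashrightarrow\PP^2$. Then no $(-1)$-curve of $\wh X$ is contracted in both $X_1$ and $\PP^2$. All the exceptional curves of both maps lie in the boundary $\wh X\setminus U_1$.

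Suppose that some center of $\wh X\to X_1$ is not a $\Qb$-point, and take the first such center. It is not a node of the boundary. So its preimage in $\wh X$ is a tree of rational curves, attached to the rest of the boundary at one point. This tree contains a $(-1)$-curve, and hence a curve that is not contracted in $\PP^2$. Among the curves of the tree that are not contracted, let $E$ be one farthest from the point of attachment.

A branch of the tree beyond $E$ would be a connected component of the exceptional locus of $\wh X\to\PP^2$. It would contain a $(-1)$-curve, contrary to minimality. So $E$ meets the rest of the boundary in just one point, and the complement of this point in $E$ embeds in $\PP^2$. If the image of $E$ is $\Gamma$, then $\Gamma$ has at most one singular point, which we have excluded. Otherwise the image of $E$ meets $U$ in a closed affine line. As $U$ is $\Q$-acyclic, this contradicts Theorem \ref{noline}.

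Thus $\wh X$ and its boundary components are defined over $\Qb$. Then so are the contraction to $\PP^2$ and the curve $\Gamma$.

By Theorem \ref{wak}, this applies whenever there are at least three cusps. The rational cuspidal curves of degree $d$ with at least three cusps form a constructible set, and we have shown that it is a countable union of orbits. Over $\C$ such a union must be finite.
\end{proof}

We finish by returning to ideals. Let $(A,\m)$ be the local ring of a point on a complex algebraic surface, and let $I$ be an $\m$-primary ideal. Then $I$ has a reduction $J$ with two generators. Gaffney and Vitulli \cite[Section 4]{GV} showed that ${}^*J=J+I_>$ for such a reduction, where $I_>$ consists of the elements whose value exceeds that of $I$ at every Rees valuation of $I$. So two elements seldom generate $I$ up to weak subintegral closure. The next result gives the exact number needed in general, even if we are allowed to pass to powers.

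\begin{corollary}\label{ideals}
Let $w(I)$ be the least number of generators of an ideal $J$ with $J\subset I\subset{}^*J$.
\begin{enumerate}
\item We always have $w(I)\le4$.
\item Suppose that the closed fiber of the blow-up of $I$ contains a smooth very general curve of genus at least $4$. Then $w(I^n)=4$ for every $n\ge1$.
\end{enumerate}
In particular, (2) applies to the maximal ideal at the vertex of the cone over any projective embedding of such a curve.
\end{corollary}

\begin{proof}
Generators of $I$ embed the closed fiber $E$ of the blow-up in a projective space. Since $E$ is a curve, four general linear combinations of them define an injective morphism $E\to\PP^3$. They generate a reduction $J$ of $I$, and the finite map from the blow-up of $I$ to that of $J$ is bijective. For $h\in I$, the blow-up of $J+(h)$ lies between these two, so it also maps homeomorphically to the blow-up of $J$. By \cite[Section 3]{GV} we get $h\in{}^*J$. This proves (1).

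Now suppose that $J\subset I^n\subset{}^*J$ and that $J$ has three generators. The extension $A[Jt]\subset A[I^nt]$ is weakly subintegral by \cite[Lemma 3.2]{VL}. So the blow-up of $I^n$, which is the blow-up of $I$, maps bijectively to that of $J$. The closed fiber of the latter lies in $\PP^2$. Hence $E$ has an injective morphism to $\PP^2$. Under the hypothesis of (2), this contradicts Corollary \ref{injective}.
\end{proof}

\end{document}
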